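\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\case}[1]{\par\smallskip\noindent\textbf{#1}}

\begin{document}

\title{An LP-based $\frac43$-approximation algorithm for the graphic TSP,\\ with an application to the $s$-$t$ path TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm for the graphic Traveling Salesman Problem (TSP) whose tour costs at most $\frac43$ times the value of the subtour LP. This proves the $\frac43$ conjecture for graphic metrics. For the graphic $s$-$t$ path TSP, it yields a $(\frac43+\epsilon)$-approximation algorithm, and an LP-based bound that is asymptotically tight for every distance between $s$ and $t$.
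\end{abstract}

\section{Introduction}

For the metric TSP, the factor $\frac32$ of Christofides \cite{Chr76} stood until Karlin, Klein, and Oveis Gharan \cite{KKO21} lowered it by a tiny constant. The integrality ratio of the subtour LP is conjectured to be $\frac43$ (see \cite{Goe95}), and the matching lower bound is given by graphic metrics. For the metric $s$-$t$ path TSP, a line of work started by An, Kleinberg, and Shmoys \cite{AKS15} reached the factor $\frac32$ in \cite[Zenklusen]{Zen19}. Then \cite[Traub, Vygen, and Zenklusen]{TVZ} reduced the path version to the tour version at a loss of any $\epsilon>0$, both for general and for graphic metrics.

For the graphic TSP, \cite[Oveis Gharan, Saberi, and Singh]{OSS11} was the first to go below $\frac32$. The factor then dropped to $1.461$ in \cite[M\"omke and Svensson]{MS16}, to $\frac{13}{9}$ in \cite[Mucha]{Muc14}, and to $\frac75$ in \cite[Seb\H{o} and Vygen]{SV14}. Very recently, \cite[Gupta, Sohrabi, and Tun\c{c}el]{GST26} obtained $\frac{89}{64}\approx1.3906$. The factor $\frac43$ was known for special classes, such as subcubic graphs \cite{MS16}. For the graphic $s$-$t$ path TSP, \cite{SV14} gave the factor $\frac32$, and \cite[Gao]{Gao13} gave a much simpler LP-based algorithm with the same guarantee. The paper \cite[Traub and Vygen]{TV18} reached $1.497$ and asked how the integrality ratio depends on the distance between $s$ and $t$. The best factor so far, $\frac{89}{64}+\epsilon$, follows from \cite{GST26} and \cite{TVZ}.

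In this paper, we prove that the integrality ratio for the graphic TSP is exactly $\frac43$, by a polynomial-time algorithm (Theorem \ref{thm:tour}). For the graphic $s$-$t$ path TSP we obtain the factor $\frac43+\epsilon$. We also find a solution of cost at most $\min\{\frac43\lambda_{st}+\frac13d,\ 2\lambda_{st}-d\}$, where $\lambda_{st}$ is the LP value and $d$ is the distance between $s$ and $t$ (Theorem \ref{thm:path}). This bound implies the bound $\frac32\lambda_{st}$ of \cite{SV14,Gao13}, and it is asymptotically tight for every value of $d/\lambda_{st}$.

Our parity correction is that of M\"omke and Svensson \cite{MS16}. Seb\H{o} and Vygen \cite{SV14} observed that, along an ear decomposition, it costs $\frac43$ per vertex plus $\frac23$ per pendant ear. Our main observation is that the extra $\frac23$ disappears if the pendant ear passes through a cycle that can be attached to the rest of the graph at a third vertex. We therefore round the LP solution to a half-integral triangle-free $2$-matching, and build the ears out of its components. Every pendant ear then either pays for itself or contains a vertex that the LP pays for. Two further ingredients have earlier sources. Averaging over the $2$-factors of a cubic graph, with special care for short cycles, is due to Boyd, Sitters, van der Ster, and Stougie \cite{BSSS14}. Contracting small subgraphs and then starting from a $2$-matching or $2$-edge-cover is a known strategy for the $2$-edge-connected spanning subgraph problem \cite{HVV19,GGJ23}.

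\section{Preliminaries}

Let $G=(V,E)$ be a connected simple graph with $n\ge2$ vertices. A \emph{tour} is a multiset of edges that forms a connected spanning multigraph with all degrees even. For $s\neq t$, an \emph{$s$-$t$ tour} is defined in the same way, except that exactly $s$ and $t$ have odd degree. The graphic TSP and the graphic $s$-$t$ path TSP ask for a smallest tour and a smallest $s$-$t$ tour.

For $S\subseteq V$, let $\delta(S)$ and $E[S]$ be the sets of edges with exactly one end and with both ends in $S$. We write $x(F)=\sum_{e\in F}x_e$. We often identify a subgraph $B$ with its vertex set, so $|B|$ counts vertices. The subtour LP is
\[
\begin{array}{rrll}
\hbox{({\bf L.P.1})}\quad {\rm minimize}: & x(E) & & \\
{\rm subject~to}: & x(\delta(S)) & \geq 2 & \forall\, \emptyset\subsetneq S\subsetneq V\\
 & x_e & \geq 0 & \forall\, e\in E.
\end{array}
\]
Denote its value by $\lambda(G)$. Let $\lambda_{st}(G)$ be the value obtained when the right-hand side is lowered to $1$ for the sets with $|S\cap\{s,t\}|=1$. This is a lower bound on the size of an $s$-$t$ tour, and also on the value of the LP in \cite{Gao13}. Summing the degree constraints gives $\lambda(G)\ge n$ and $\lambda_{st}(G)\ge n-1$.

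\begin{lemma}\cite{GB93}\label{lem:pars}
On a complete graph with at least three vertices and metric costs, the minimum cost of a vector satisfying the constraints of (L.P.1) does not change if we also require $x(\delta(v))=2$ for all $v$.
\end{lemma}

An edge set of a multigraph is \emph{even} if every vertex has even degree in it. A random even set is \emph{uniform} if it contains each edge with probability exactly $\frac23$.

\begin{lemma}\cite{EJ73}\label{lem:unif}
Every bridgeless multigraph has a uniform even set. Its distribution can be listed in polynomial time.
\end{lemma}

Indeed, by \cite{EJ73} the convex hull of the even sets consists of the vectors $0\le z\le1$ with $z(J)-z(\delta(S)\setminus J)\le|J|-1$ for all $S$ and all $J\subseteq\delta(S)$ of odd size. The all-$\frac23$ vector satisfies these inequalities, and it can be decomposed by the ellipsoid method \cite{GLS81}.

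An even set contains at most two edges of a cut of size three. Hence \emph{a uniform even set always contains exactly two edges of such a cut, each pair with probability $\frac13$.} We will sometimes couple two listed distributions so that given events of equal probability coincide. This can be done so that the new list is no longer than the two old lists together.

\begin{lemma}\cite{LEC67}\label{lem:order}
Let $u\ne v$ be vertices of a multigraph that is connected and has no cut vertex after the edge $uv$ is added. In polynomial time, the vertices can be ordered from $u$ to $v$ so that every other vertex has an earlier and a later neighbor.
\end{lemma}

\begin{lemma}\cite{TVZ}\label{lem:TVZ}
Let $\alpha>1$ and $\epsilon>0$. If the graphic TSP has a polynomial-time $\alpha$-approximation algorithm, then the graphic $s$-$t$ path TSP has a polynomial-time $(\alpha+\epsilon)$-approximation algorithm.
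\end{lemma}

\section{LP-based $\frac43$-approximation algorithm}

We first partition the graph into parts, then bound the cost of walking through a part, and then join the parts by ears. The algorithm and the main theorems follow these lemmas.

\subsection{Partitioning the graph}

Fix an optimal solution $x^*$ of (L.P.1). We call $G$ \emph{reduced} if $n\ge4$, $G$ is $2$-connected, and
\begin{equation}\label{eq:red}
\tfrac43\,x^*(E[Q])<\left\lfloor\tfrac32|Q|\right\rfloor-2\qquad\text{for every cycle $Q$ with } 4\le|Q|\le7 .
\end{equation}
The right-hand sides are $4,5,7,8$. We assume that $G$ is reduced until Theorem \ref{thm:tour}, whose proof deals with the other graphs.

A \emph{port} of a subgraph $B$ is a vertex of $B$ with a neighbor in $V\setminus B$. A cycle $Q$ is \emph{thin} if it has exactly two ports, they are not consecutive on $Q$, and no edge of $G$ joins the two paths that remain of $Q$ when the ports are deleted.

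\begin{lemma}\label{lem:red}
On a cycle of length $4$ or $5$, any two vertices that are not ports are adjacent in $G$. Every thin cycle has length at least $8$.
\end{lemma}
\begin{proof}
Two nonadjacent vertices of $Q$ that are not ports give $x^*(E[Q])\ge4$, which contradicts \eqref{eq:red} for $|Q|\le5$. Now let $Q$ be thin, and let $Z$ be one of its two paths. The edges meeting $Z$ have total value $\frac12\big(\sum_{v\in Z}x^*(\delta(v))+x^*(\delta(Z))\big)\ge|Z|+1$. The two paths give disjoint subsets of $E[Q]$. So $x^*(E[Q])\ge|Q|$, and \eqref{eq:red} forces $|Q|\ge8$.
\end{proof}

Let $P$ be the set of vectors $y\in[0,1]^E$ with $y(\delta(v))\le2$ for every vertex $v$ and $y(E[\Delta])\le2$ for every triangle $\Delta$. A vector is \emph{tidy} if its entries are in $\{0,\frac12,1\}$ and its $\frac12$-edges form vertex-disjoint odd cycles. We call these cycles \emph{rings}. To \emph{round a ring $O$ at $v\in O$} means to give value $1$ to the perfect matching of the path $O-v$, and value $0$ to the other edges of $O$.

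\begin{lemma}\label{lem:tidy}
A tidy $y\in P$ with $y(E)\ge2n-\lambda(G)$ can be found in polynomial time.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:pars} to the metric completion of $G$. We get a feasible vector with all degrees $2$, total value $n$, and cost at most $\lambda(G)$. Pairs outside $E$ cost at least $2$, so they carry value at most $\lambda(G)-n$. The degree and cut constraints bound the value inside any nonempty proper subset $S$ by $|S|-1$. Hence the restriction to $E$ is a point $y\in P$ with $y(E)\ge2n-\lambda(G)$.

We maintain such a point $y$ and a family $\mathcal T$ of vertex-disjoint triangles of $y$-value $2$. Initially $\mathcal T$ is empty. Let
\[
P(\mathcal T)=\{z\in[0,1]^E:\ z(\delta(v))\le2\ \ \forall v\in V,\quad z(E[\Delta])=2\ \ \forall\Delta\in\mathcal T\}.
\]
Every $z\in P(\mathcal T)$ satisfies the constraint of each triangle $\Delta'$ that meets some $\Delta\in\mathcal T$. If they share only a vertex, then the two edges of $\Delta$ at this vertex have total value at least $1$, so those of $\Delta'$ have total value at most $1$. If they share exactly two vertices $a,b$, then $z(E[\Delta'])\le z(\delta(a))+z(\delta(b))-z(E[\Delta])\le2$.

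We claim that $z(E)$ has a tidy maximizer over $P(\mathcal T)$. Replace the edges of each triangle $abc\in\mathcal T$ by a star with a new center $o$, and substitute $z_{oa}=1-z_{bc}$, $z_{ob}=1-z_{ac}$, $z_{oc}=1-z_{ab}$. The constraints now say that $o$ has degree exactly $1$, that $a,b,c$ have degree at most $1$, and that vertices outside the triangles have degree at most $2$. Take an optimal extreme point. A vertex with a tight constraint cannot meet exactly one fractional edge, and the tight constraints determine the fractional values. So the fractional edges form disjoint cycles, these cycles are odd, and the values are $\frac12$.

Suppose that a center $o$ lies on a ring, say $z_{ob}=z_{oc}=\frac12$ and $z_{oa}=0$, and that $a$ also lies on a ring. If the rings differ, round them at $o$ and $a$, and set $z_{oa}=1$. If they coincide, set $z_{oa}=\frac12$ and give the values $0,1,0,\ldots,0$ to the $o$-$a$ path of odd length on the ring. Both operations preserve tidiness and all degrees, and they reduce the number of $\frac12$-edges. When neither applies, undo the substitution. A ring through $b,o,c$ becomes a ring through $b,a,c$, and the rings remain disjoint. This proves the claim.

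If this maximizer $z$ lies in $P$, we are done. Otherwise, move $y$ towards $z$ as far as $P$ allows. This does not decrease $y(E)$, and some triangle violated by $z$ now has $y$-value $2$. That triangle is disjoint from those in $\mathcal T$. Add it to $\mathcal T$ and repeat. This happens at most $n/3$ times.
\end{proof}

A \emph{cluster} is a $2$-connected subgraph of $G$ that is the union of vertex-disjoint odd cycles, again called rings, and vertex-disjoint paths, called \emph{threads}, with the following properties. Each thread has at least three vertices. The ring vertices are exactly the ends of the threads. No two ring edges form a cut of the cluster. Thus ring vertices have degree $3$, all other vertices have degree $2$, and the number of rings is even and positive.

\begin{lemma}\label{lem:parts}
In polynomial time, we can find a partition of $V$ into \emph{parts}, a set $F\subseteq E$, and a set $W\subseteq V$ with $|W|\le2(\lambda(G)-n)$, such that:
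\begin{enumerate}
\item[(i)] each part is a single vertex, a cycle of length at least $4$, or a cluster;
\item[(ii)] $F$ is a forest when the parts are contracted;
\item[(iii)] each single-vertex part outside $W$ meets at least two edges of $F$;
\item[(iv)] no edge of $F$ meets a part that is a thin cycle.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $y$ from Lemma \ref{lem:tidy} and fix $W=\{v:y(\delta(v))<2\}$. The degrees are integers, so $|W|\le2n-2y(E)\le2(\lambda(G)-n)$. Start with $F=\emptyset$, and let $D$ denote the support graph of the current $y$. We keep three invariants: $y\in P$ is tidy; $F$ is a forest when the components of $D$ are contracted; and $y(\delta(v))+|F\cap\delta(v)|\ge2$ for $v\notin W$.

We repeatedly perform the first applicable operation below. Each one reduces the number of $\frac12$-edges and adds no edge to $D$. Only the triangle constraints need an argument, and a newly violated triangle must contain an edge that was raised from $\frac12$ to $1$.

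\case{Operation 1:} Two edges of a ring $O$ form a cut of $D$. They split $O$ into a path $q_1,\ldots,q_m$ with $m$ even and a path with an odd number of vertices. Choose the two edges so that $m$ is smallest, and let $vq_1$ be the one at $q_1$. Round $O$ at $v$, and add $vq_1$ to $F$. Both cut edges get value $0$, so $vq_1$ joins two new components of $D$ that come from the same old one.

No $\frac12$-edge meets $O$ any more, and the raised edges are disjoint. So a violated triangle would have values $1,1,1$ with only one edge raised. Its value would have been $\frac52$ before, which is impossible.

\case{Operation 2:} A $1$-edge $ij$ is a chord of a ring $O$. Call such a chord \emph{short} if its ends have distance $2$ on $O$, and choose $ij$ short if possible. Set $y_{ij}=\frac12$, and give the values $1,0,1,\ldots,1$ to the $i$-$j$ path of odd length on $O$.

A violated triangle has exactly one raised edge, so its other edges are unchanged and have values $\frac12$ and $1$. It therefore consists of the two edges of $O$ at $i$ or at $j$, say $hi$ and $ik$, and a short chord $hk$. Then $ij$ is short too, and we may name $h,k$ so that $h,i,k,j$ are consecutive on $O$. Only two edges of $D$ left these four vertices, both on $O$. So Operation 1 was applicable, a contradiction.

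\case{Operation 3:} A $1$-edge $ij$ joins two different rings. Set $y_{ij}=0$, and give the values $1,0,1,\ldots,1$ to each of the two rings, starting and ending at $i$ and at $j$, respectively.

A violated triangle has values $1,1,1$, and at least two of its edges were raised. These are the two ring edges at $i$ or at $j$. The third edge is not a ring edge, as it would then have value $0$. So it is a chord, and Operation 2 was applicable, a contradiction.

\smallskip
Consider the final $D$. A component without a ring is a path, possibly trivial, or a cycle of length at least $4$. Now take a component with a ring. Each ring vertex meets a $1$-edge, and this edge is not a bridge, because otherwise the two ring edges at that vertex would form a cut. Every maximal path of $1$-edges has an end on a ring, so the component is bridgeless. Having maximum degree $3$, it is $2$-connected. Since no operation applies, it is a cluster. Let the parts be the cycles, the clusters, and the individual vertices of the path components. Add the edges of the path components to $F$. Then (i)--(iii) hold.

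For (iv), consider an edge $vq_1$ added by Operation 1. Afterwards $y(\delta(v))\le1$, so $v$ is a single-vertex part. Suppose that the part of $q_1$ is a thin cycle $Q$. Then $q_1$ is one of its ports. Just after the operation, $D$ contains $Q$, and each $q_i$ has at most two edges in $D$. Hence $Q$ avoids the odd path of $O$, and it uses the new matching edge at every $q_i\in Q$. In particular, $q_2$ lies on one of the two paths of $Q$ between the ports. Call this path $Z$.

Follow $O$ from $q_2$ to $v$, avoiding $q_1$. We can leave $Z$ only through the second port, which is therefore some $q_i$ with $3\le i\le m$. After $q_i$ we reach $v$ without meeting a port, so the successor of $q_i$ is not on $Q$. Thus the matching edge at $q_i$ is $q_{i-1}q_i$, and $i$ is even. Before the operation, each port had three edges in $D$: two on $Q$ and one leaving $Q$. So $q_1q_2$ and $q_{i-1}q_i$ were the only edges of $D$ leaving $Z$. The path $q_2,\ldots,q_{i-1}$ contradicts the minimality of $m$.
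\end{proof}

\subsection{Walking through a part}

The next lemma saves an additive $\frac13$ over the bound that holds for all bridgeless cubic multigraphs.

\begin{lemma}\label{lem:cubic}
Let $K$ be a connected bridgeless cubic multigraph on $m$ vertices with a $K_4$ minor. In polynomial time, we can list a uniform even set of $K$ whose expected number of cycles is at most $\frac m6+\frac13$.
\end{lemma}
\begin{proof}
We begin with a bound for any uniform even set $C$ of any connected bridgeless cubic $K$. Note that $C$ is a $2$-factor. Let $S$ and $T$ be disjoint, each a vertex or a chordless cycle, with $K-S$ and $K-T$ connected. Contract $S$ and $T$, and order the vertices from $S$ to $T$ by Lemma \ref{lem:order}. Let $p_i$ be the number of other vertices with exactly $i$ edges to later vertices. Then $p_1+p_2=m-|S|-|T|$ and $p_1-p_2=|\delta(S)|-|\delta(T)|$. If a cycle of $C$ avoids $T$ and is not $S$, then its last vertex has exactly one edge to a later vertex, and this edge is not in $C$. So the expected number of such cycles is at most
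\begin{equation}\label{eq:cyc}
\tfrac13p_1=\tfrac16\big(m-|S|-|T|+|\delta(S)|-|\delta(T)|\big).
\end{equation}
Taking two vertices for $S$ and $T$ shows that $C$ has at most $\frac m6+\frac23$ cycles in expectation. If $T$ is a cycle not contained in $C$, then the number of cycles of $C$ meeting $T$ is at most the number of edges of $T$ outside $C$. So for a cycle $T$, the expected number of cycles meeting $T$ is at most $\frac13|T|+\Pr[T\text{ is a cycle of }C]$.

Now we use induction on $m$. For $K_4$ the lemma is clear. Otherwise we take the first case that applies.

\case{Case 1:} $K$ has a cut of size $2$. On each side, join the two ends of the cut edges by a new edge. One of the two resulting cubic multigraphs has a $K_4$ minor. Use induction for it and the general bound for the other. Couple the two sets so that the new edges occur together, and combine them. The expected number of cycles is at most $\frac m6+\frac13+\frac23-\frac23$.

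\case{Case 2:} $K$ has a cut of size $3$ with more than one vertex on each side. Contracting either side gives a $3$-edge-connected cubic graph on at least four vertices, which has a $K_4$ minor. Use induction for both, and couple the sets so that they agree on the cut. We get at most $\frac{m+2}6+\frac23-1=\frac m6$ cycles in expectation.

\smallskip
From now on $K$ is $3$-edge-connected and has no triangle. So a cycle of length $4$ or $5$ is chordless, and deleting its vertices leaves a connected graph.

\case{Case 3:} $K$ has a cycle $T=v_1v_2v_3v_4$. Let $e_i$ be the edge leaving $T$ at $v_i$. Replace $T$ by two adjacent vertices, one incident with $e_1,e_3$ and the other with $e_2,e_4$. The result is bridgeless, so it has a uniform even set. With probability $\frac13$, this set contains all four $e_i$. Otherwise it contains exactly two, $e_i$ and $e_{i+1}$ (indices modulo $4$). The marginals imply that the pairs $e_1e_2$ and $e_3e_4$ have the same probability $\alpha$, and that each of the other two pairs has probability $\frac13-\alpha$.

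We extend the set to $K$. For the pair $e_ie_{i+1}$, take all edges of $T$ except $v_iv_{i+1}$. If all four $e_i$ occur, take $v_1v_2,v_3v_4$ with total probability $\alpha$, and $v_2v_3,v_4v_1$ with total probability $\frac13-\alpha$. The result is uniform and never contains the cycle $T$. By \eqref{eq:cyc} with a single vertex as $S$, it has at most $\frac{m-6}6+\frac43$ cycles in expectation.

\case{Case 4:} $K$ has girth at least $5$. Take any uniform even set $C$. If $K$ has no two disjoint $5$-cycles, then $C$ has at most $\frac{m+1}6$ cycles. Otherwise let $S$ and $T$ be disjoint $5$-cycles. The number $|C\cap\delta(T)|$ is at most $4$ and has mean $\frac{10}3$. So $T$ is a cycle of $C$ with probability at most $\frac16$, and likewise for $S$. By \eqref{eq:cyc}, the expected number of cycles is at most $\frac{m-10}6+\frac53+\frac16+\frac16=\frac m6+\frac13$.
\end{proof}

\begin{corollary}\label{cor:subcubic}
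A $2$-connected multigraph on $m$ vertices, with maximum degree $3$ and a $K_4$ minor, has a uniform even set $C$ with $\mathbb E\big[|C|+2(\kappa(C)-1)\big]\le\frac43(m-1)$. Here $\kappa(C)$ is the number of components of $C$, including isolated vertices.
\end{corollary}
\begin{proof}
Let $m_i$ vertices have degree $i$. Suppress the vertices of degree $2$ and apply Lemma \ref{lem:cubic}. Then $\mathbb E|C|=m_3+\frac23m_2$ and $\mathbb E\,\kappa(C)\le\frac13m_2+\frac16m_3+\frac13$.
\end{proof}

A part that is a cycle or a cluster is called a \emph{piece}. For vertices $a,b$ of a piece $B$, let $\tau(a,b)$ be the length of a shortest $a$-$b$ walk in $G[B]$ that visits all of $B$. Write $\tau=\tau(a,a)$, which does not depend on $a$. A triple $(a,b,c)$ of vertices of $B$, not necessarily distinct, is \emph{cheap} if
\[
\tau(a,b)+\tau(a,c)+\tau(b,c)\le4|B|-6 .
\]

\begin{lemma}\label{lem:piece}
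Let $B$ be a piece and let $a,b\in B$, possibly with $a=b$.
\begin{enumerate}
\item[(i)] $B$ has a $2$-connected spanning subgraph of maximum degree at most $3$ in which $a$ and $b$ have degree $2$.
\item[(ii)] $\tau\le\frac43(|B|-1)$ and $2\tau(a,b)+\tau\le4(|B|-1)$.
\item[(iii)] If $a,b$ are ports and $B$ is not a thin cycle, then $(a,b,c)$ is cheap for some port $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $G$ is $2$-connected, a piece with a port has at least two ports. We will also use the following observation.

\smallskip\noindent
$(*)$ \emph{Let $a\ne b$, and let $B'$ be a $2$-connected spanning subgraph of $G[B]$. If $B'$ with a new edge $ab$ has maximum degree $3$ and a $K_4$ minor, then $2\tau(a,b)+\tau\le4|B|-6$.}

\smallskip\noindent
To see this, take $C$ from Corollary \ref{cor:subcubic} and drop the new edge, which does not change the components. Connect the components by doubled edges of $B'$. We get an $a$-$b$ walk with probability $\frac23$ and a closed walk otherwise. The expected length is at most $\frac43(|B|-1)-\frac23$.

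\case{Case 1:} $B$ is a cycle. Then (i) is trivial, and $\tau=|B|\le\frac43(|B|-1)$. If $a\ne b$ and an $a$-$b$ arc has length $\ell$, then $\tau(a,b)\le|B|+\ell-2$: double the arc and delete both copies of one of its edges. Summing over the two arcs gives (ii). Summing over three arcs shows that any three distinct vertices form a cheap triple. Also, $(a,a,c)$ is cheap whenever $G[B]$ has a Hamiltonian $a$-$c$ path, since $|B|\ge4$.

For (iii), first let $a\ne b$. If there is a third port, take it as $c$. Otherwise, as $B$ is not thin, either $a,b$ are consecutive or a chord joins the interiors of the two arcs. Then $c=a$ works, by the Hamiltonian path or by $(*)$.

Now let $a=b$. If $|B|\ge6$, take $c=a$. If a neighbor of $a$ on the cycle is a port, take it as $c$. In the remaining case $|B|\le5$, and the two neighbors of $a$ are adjacent by Lemma \ref{lem:red}. Then there is a Hamiltonian path from $a$ to every other vertex of $B$, so any other port works.

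\case{Case 2:} $B$ is a cluster. Every cut meets each ring in an even number of edges. So deleting at most one edge from each ring keeps $B$ connected and bridgeless, and hence $2$-connected. This proves (i) unless $a,b$ are distinct nonconsecutive vertices of one ring $O$.

In that case, orient $O$, and write $v^-$ and $v^+$ for the predecessor and successor of $v$. We delete either $aa^+,bb^+$ or $aa^-,bb^-$. If both choices fail, then $B$ has cuts $\{aa^+,bb^+,g\}$ and $\{aa^-,bb^-,g'\}$ with $g,g'$ not on $O$. These cuts divide $B$ into four sets, which contain $a$, $b$, and the two paths of $O-\{a,b\}$, respectively. Exactly two edges of $O$ leave each set, so $g$ or $g'$ must leave it too. This forces $g\ne g'$. Then $g$ crosses only the first cut and $g'$ only the second, so together they leave only three of the four sets. This contradiction proves (i).

Next, suppose that all vertices of a ring $O$ have degree $3$ in a $2$-connected spanning subgraph $B'$ of $B$. Each component of $B'-V(O)$ sends at least two edges to $O$. As $|O|$ is odd, some component sends at least three, so $B'$ has a $K_4$ minor. With $B'=B$, Corollary \ref{cor:subcubic} gives $\tau\le\frac43(|B|-1)$.

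Both (ii) and (iii) now follow once we show $2\tau(a,b)+\tau\le4|B|-6$ for all $a\ne b$. If some ring contains neither $a$ nor $b$, apply $(*)$ to the subgraph constructed for (i). Otherwise there are exactly two rings, one through $a$ and one through $b$. Round them at $a$ and at $b$. The two matchings and the threads form an $a$-$b$ path and some $k$ cycles, which together partition $B$. Each cycle contains at least two threads, since a cycle with one thread would be left by just two edges, both ring edges. So $|B|\ge6k+3$ and $\tau(a,b)\le|B|-1+2k\le\frac43|B|-2$. Hence $2\tau(a,b)+\tau\le4|B|-\frac{16}3$. The left-hand side is an integer, so it is at most $4|B|-6$.
\end{proof}

This proof constructs its walks in polynomial time. From now on, $\tau(a,b)$ and $\tau$ refer to the shortest of the walks so constructed. Lemma \ref{lem:piece} remains true with this meaning.

\subsection{Joining the parts}

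Extend $F$ to a set $R\subseteq E$ that is a spanning tree when the parts are contracted. We grow a set $X\subseteq V$, which is always a union of parts that induces a subtree of $R$. We also grow a directed multigraph $H$, whose nodes are parts and whose edges are copies of edges of $G$. Connectivity always refers to the underlying undirected graph. If there is a piece, then $X$ and $H$ start as one piece, called the \emph{root}. Otherwise they start as the two ends of an edge of $R$. In that case one end is the root, and $H$ contains the edge, directed towards the root.

An \emph{ear} consists of distinct parts $B_1,\ldots,B_k$ outside $X$, with $k\ge1$, and $k+1$ edges that join $X,B_1,\ldots,B_k,X$ in this order. We require that exactly one of these edges is not in $R$, and that the first and last edges meet $X$ in distinct vertices, the \emph{ends} of the ear. After the parts of an ear are added, $X$ again induces a subtree of $R$, and the new edges of this subtree lie on the ear.

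\begin{lemma}\label{lem:ear}
Let $Y\subseteq X$. If a component of $G-X$ has neighbors in both $Y$ and $X\setminus Y$, then there is an ear through this component with one end in $Y$ and the other in $X\setminus Y$.
\end{lemma}
\begin{proof}
For $v\notin X$, let $\pi(v)$ be the vertex at which the path in $R$ from the part of $v$ reaches $X$. For $v\in X$, let $\pi(v)=v$. A path from $Y$ through the component to $X\setminus Y$ has an edge $uv$ with $\pi(u)\in Y$ and $\pi(v)\notin Y$. This edge joins different parts and is not in $R$. The paths in $R$ from $u$ and $v$ to $X$ share no part outside $X$. Together with $uv$, they form the ear.
\end{proof}

In particular, an ear exists as long as $X\ne V$, because $G$ is $2$-connected. We repeat the following round until $X=V$. Take the ear \emph{requested} by the previous round, or any ear if there was no request, and add its parts to $X$. If all these parts are thin cycles and none has a neighbor outside the new $X$, we \emph{set the ear aside}, and the round ends. No later ear or edge will meet these parts. Otherwise we choose one part of the ear as its \emph{leader}, using the first available option:
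\begin{itemize}
\item a piece that is not a thin cycle;
\item a single vertex such that no other single vertex lies between it and the ear edge outside $R$;
\item a thin cycle with a neighbor outside $X$.
\end{itemize}
We add the ear to $H$, with its edges directed away from the leader. If the leader is a single vertex, the round ends. Otherwise, let the leader be the piece $B$, and let its two out-edges start at $a,b\in B$, possibly with $a=b$.
\begin{enumerate}
\item[(L1)] If some component of $G-X$ has neighbors in both $B$ and $X\setminus B$, request an ear with one end in $B$ and the other in $X\setminus B$.
\end{enumerate}
Suppose that (L1) does not apply. Let $A$ be the set of vertices of $B$ with a neighbor in $X\setminus B$, and let $I$ be the set of those with a neighbor outside $X$. The set of ports is $A\cup I$, and $a,b\in A$. By $2$-connectivity, $|A|\ge2$, and each component of $G-X$ adjacent to $B$ has at least two neighbors in $I$. To \emph{add an out-edge at} $c\in A$ means to add to $H$ a new copy of an edge from $c$ to $X\setminus B$, directed away from $c$.
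\begin{enumerate}
\item[(L2)] If $I=\emptyset$, then $B$ is not thin. Add an out-edge at a port $c$ such that $(a,b,c)$ is cheap.
\end{enumerate}
Now let $I\ne\emptyset$. If $a\ne b$, put $b'=b$. If $a=b$, choose $b'\in A\setminus\{a\}$, with $\{a,b'\}\ne I$ if possible, and add an out-edge at $b'$.
\begin{enumerate}
\item[(L3)] If $I\ne\{a,b'\}$, request an ear with an end in $I\setminus\{a,b'\}$.
\item[(L4)] If $I=\{a,b'\}$, request an ear with ends $a$ and $b'$. If $a\ne b$, also add an out-edge at a port $c$. Here $c=a$ if $B$ is thin, and otherwise $c$ is chosen so that $(a,b,c)$ is cheap.
\end{enumerate}
These steps are possible by Lemmas \ref{lem:piece}(iii) and \ref{lem:ear}, since in (L2) and (L4) all ports lie in $A$. If (L4) applies with $a=b$, then $a$ and $b'$ are the only ports. So in that case Lemma \ref{lem:piece}(iii) shows that the triple $(a,b',a)$ of starting vertices is cheap, unless $B$ is thin.

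A leader is \emph{subsidized} if it requests an ear that is then set aside. A node $v$ of a directed multigraph with a root is \emph{fed} if it has an in-neighbor that is still connected to the root after $v$ is deleted.

\begin{lemma}\label{lem:H}
The final $H$ is acyclic and bridgeless, and the root is its only node without an out-edge. Moreover:
\begin{enumerate}
\item[(i)] If $B$ is a node and $M$ is a component of $H-B$ not containing the root, then all edges between $M$ and $B$ are directed into $B$, and they meet at least two vertices of $B$.
\item[(ii)] A single-vertex leader outside $W$ is fed, and so is an unsubsidized leader of type (L1).
\item[(iii)] A leader of type (L2), (L3) or (L4) is not fed, and its in-edges end in $I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every edge of an ear, and every added out-edge, leads to an older part or away from the leader within one ear. So $H$ is acyclic. It is bridgeless because it is built from ears and additional edges. Each part other than the root receives an out-edge when it enters $H$.

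For (i), every out-edge of $B$ starts a directed path to the root, so it does not enter $M$. All other parts that entered $H$ no later than $B$ are connected to the root in $H-B$. Hence the first ear that meets $M$ comes after $B$. All its parts lie in $M$, so both its ends lie in $B$.

For (ii), let $v\notin W$ be a single-vertex leader. One of its two ear edges is outside $R$ or meets a thin cycle. By Lemma \ref{lem:parts}(iv), this edge is not in $F$. By Lemma \ref{lem:parts}(iii), some edge of $F$ at $v$ lies on a later ear. That ear is not set aside, again by Lemma \ref{lem:parts}(iv). So $v$ has an in-edge, and it is fed by (i). An unsubsidized leader of type (L1) is fed by the ear that it requested.

For (iii), each in-edge of the leader $B$ comes from a component of $G-X$ all of whose neighbors lie in $B$.
\end{proof}

\paragraph{Expanding pieces.}
We \emph{expand} every piece $B$ of $H$ that has an in-edge at a vertex $u$ where none of its out-edges starts. By Lemma \ref{lem:H}(iii), such a piece is not a leader of type (L2) or (L4). So, unless it is the root, it has one or two out-edges at a vertex $a$, and at most one further out-edge, at a vertex $b'\neq a$. If $B$ is the root, we choose any $a\in B\setminus\{u\}$ as the new root. Replace the node $B$ by a subgraph $B'$ from Lemma \ref{lem:piece}(i) in which $u$, and $b'$ if it exists, have degree $2$. Order $B'$ from $u$ to $a$ by Lemma \ref{lem:order}, and direct its edges forward.

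Call the result $H'$. Its nodes are vertices of $G$ and the remaining, \emph{shrunk}, pieces. It is acyclic and bridgeless, and the root is its only node without an out-edge.

\begin{lemma}\label{lem:fed}
Every vertex of $G$ that is a node of $H'$ has at most two out-edges. Those with two out-edges are fed, except possibly for vertices of $W$ and one vertex in each expanded subsidized leader.
\end{lemma}
\begin{proof}
For single-vertex parts, this follows from Lemma \ref{lem:H}(ii). Consider an expanded piece $B$. The degree bound holds because $a$ is last, every vertex except $u$ has an earlier neighbor in $B'$, and $u$ and $b'$ have degree $2$ in $B'$.

A vertex $v\notin\{u,a\}$ has an in-neighbor in $B'-v$. This graph is connected and contains $a$, so $v$ is fed. The vertex $u$ has an in-neighbor in a component of $H-B$. By Lemma \ref{lem:H}(i), this component contains the root or has an edge to $B'-u$, so $u$ is fed. Finally, suppose that $a$ has two out-edges. It has an in-neighbor in the connected graph $B'-a$. So it is fed if $b'$ exists, and also if $B$ is fed in $H$. Otherwise $B$ is a leader of type (L1) that is not fed, so it is subsidized.
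\end{proof}

Every in-edge of a shrunk piece ends at a vertex where an out-edge starts. A shrunk leader that is fed has type (L1) and two out-edges. We call a shrunk leader that is not fed a \emph{source}. A source of type (L1) or (L3) is subsidized. If a source has only two out-edges, we add a parallel copy of its out-edge at $a$. This does not affect which nodes are fed.

Now every source $B$ has three out-edges. Rename them $e_a,e_b,e_c$, starting at $a,b,c$. By the construction and Lemma \ref{lem:H}, we can do this so that the following hold. If $B$ has in-edges, then $a\ne b$ and the set of their ends in $B$ is exactly $\{a,b\}$. Furthermore, at least one of these statements is true:
\begin{enumerate}
\item[(S1)] $(a,b,c)$ is cheap;
\item[(S2)] $c=a$ and $B$ is subsidized;
\item[(S3)] $c=a$, $B$ is a thin cycle, and $B$ has in-edges.
\end{enumerate}

\begin{lemma}\label{lem:C}
In polynomial time, we can list a uniform even set $C$ of $H'$ with the following properties. For a shrunk piece $B$, let $T_B$ be the set of its vertices that meet an odd number of edges of $C$.
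\begin{enumerate}
\item[(i)] Every source, and every fed node with two out-edges, always has an out-edge in $C$.
\item[(ii)] If a fed shrunk leader $B$ has its out-edges at $a\ne b$, then $T_B=\{a,b\}$ with probability at most $\frac23$, and $T_B=\emptyset$ otherwise.
\item[(iii)] If a source $B$ satisfies (S3), then $T_B=\emptyset$ always. For any other source, $T_B$ is distributed as a uniformly chosen entry of the list $\{a\}\triangle\{b\}$, $\{a\}\triangle\{c\}$, $\{b\}\triangle\{c\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We modify $H'$ in two stages. First, separate each source $B$ that has in-edges into two nonadjacent nodes: $B^-$ takes the in-edges and $B^+$ takes the out-edges. Since $B$ is not fed, no cycle uses both an in-edge and an out-edge of $B$. So all cycles survive, and the pairs $B^-,B^+$ link the resulting components in a tree.

Second, replace some nodes by small trees. Replace $B^-$ by an edge $m_B$, whose two ends take the in-edges at $a$ and at $b$, respectively. Replace each fed node $v$ with two out-edges by an edge $v^-v^+$, where $v^-$ takes the in-edges and $v^+$ takes the out-edges. If this $v$ is a shrunk piece with in-edges at both $a$ and $b\neq a$, move these in-edges to two new nodes $a^-$ and $b^-$, respectively, and join both to $v^-$.

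The result is bridgeless. It suffices to find a cycle through each new edge while the trees of all other nodes are contracted. For $v^-v^+$, such a cycle exists because $v$ is fed. For $m_B$, it exists by Lemma \ref{lem:H}(i). For $a^-v^-$, take an in-edge at $a$. It comes from a component of $H'-v$ that either contains the root, and so receives the out-edges of $v$, or has an edge to $b$ by Lemma \ref{lem:H}(i). Either way we get a cycle. The edge $b^-v^-$ is symmetric.

Apply Lemma \ref{lem:unif} to each component. Going along the tree of components, couple the distributions so that $m_B$ occurs exactly when $e_b$ does if $B$ satisfies (S3), and exactly when $e_c$ does otherwise. Discarding the new edges gives a uniform even set $C$ of $H'$.

Each $v^+$ has degree $3$, and the three out-edges of a source form a cut. This gives (i). For (ii), suppose first that one of $a,b$ has no in-edge. That vertex is odd exactly when its out-edge is in $C$, which has probability $\frac23$. Otherwise $v^-$ also has degree $3$. With probability $\frac13$ the edge $v^-v^+$ is absent. Then $a^-v^-$, $b^-v^-$ and both out-edges are present, so $T_B=\emptyset$.

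For (iii), exactly one of $e_c,e_b,e_a$ is absent, each with probability $\frac13$. The out-edges alone then give the three listed sets, in this order. The in-edges change the parities of $a$ and $b$ exactly when $m_B$ occurs. If $m_B$ is coupled with $e_c$, this exchanges the last two sets. If $m_B$ is coupled with $e_b$ and $c=a$, it makes all three sets empty.
\end{proof}

\subsection{The algorithm and its guarantee}

\begin{algorithm}[ht]
Step 1. Find the parts, the forest $F$ and the set $W$ of Lemma \ref{lem:parts}.\\

Step 2. Build $H$ from ears, and expand pieces to obtain $H'$.\\

Step 3. List the distribution of Lemma \ref{lem:C}. Perform Steps 4--6 for each set $C$ in the list.\\

Step 4. For each shrunk piece $B$, add to $C$ a walk through all of $B$. Take the closed walk of length $\tau$ if $T_B=\emptyset$, and the $u$-$v$ walk of length $\tau(u,v)$ if $T_B=\{u,v\}$.\\

Step 5. Connect the components of $(V(H'),C)$ by a minimal set of edges of $H'$, each taken twice.\\

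Step 6. For each ear that was set aside, add each of its cycles once. Add all but one of the edges joining $X,B_1,\ldots,B_k,X$ twice.\\

Step 7. Output the smallest of the resulting tours.
\caption{LP-based approximation for the graphic TSP on a reduced graph}\label{alg}
\end{algorithm}

After Step 4 all degrees are even. Steps 5 and 6 keep them even and make the multigraph connected and spanning. So Algorithm \ref{alg} outputs a tour. By the lemmas above, it is deterministic and runs in polynomial time.

\begin{lemma}\label{lem:cost}
On a reduced graph, Algorithm \ref{alg} outputs a tour of size at most
\[
\tfrac43(n-1)+\tfrac23|W|\le\tfrac43\big(\lambda(G)-1\big).
\]
\end{lemma}
\begin{proof}
We bound the expected size. Since $H'$ is acyclic, each component of $(V(H'),C)$ has a node with no out-edge in $C$. Charge each node other than the root $1$ for each of its out-edges in $C$, and $2$ if it has none in $C$. These charges pay for $C$ and for Step 5. Also charge each shrunk piece for its walk in Step 4.

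\case{Case 1:} The node is a vertex of $G$ other than the root. With one out-edge, its expected charge is $\frac23+\frac13\cdot2=\frac43$. With two out-edges, the expected charge is $\frac43$ if the vertex is fed, by Lemma \ref{lem:C}(i). Otherwise it is at most $\frac43+\frac23$. By Lemma \ref{lem:fed}, this happens only for vertices of $W$ and at most once in each expanded subsidized leader.

\case{Case 2:} The node is a shrunk piece $B$ that is neither a source nor the root. It has one out-edge, or it is fed and has two. So the first charge has mean $\frac43$. If all its edges meet $B$ in one vertex, the walk has length $\tau$. Otherwise, by Lemma \ref{lem:C}(ii), the expected length of the walk is at most $\max\{\tau,\frac23\tau(a,b)+\frac13\tau\}$. By Lemma \ref{lem:piece}(ii), the total is at most $\frac43+\frac43(|B|-1)=\frac43|B|$.

\case{Case 3:} The node is a source $B$. The first charge is $2$, and we use Lemma \ref{lem:C}(iii) for the walk. Under (S3), the total is $2+|B|\le\frac43|B|$, by Lemma \ref{lem:red}. Otherwise its mean is $2+\frac13\big(\tau(a,b)+\tau(a,c)+\tau(b,c)\big)$. This is at most $\frac43|B|$ under (S1). Under (S2), it is at most $\frac43|B|+\frac23$ by Lemma \ref{lem:piece}(ii).

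\case{Case 4:} The node is the root. A vertex is charged nothing, and a shrunk piece $B$ is charged $\tau\le\frac43(|B|-1)$.

\smallskip
Finally, Step 6 spends $|Q|+2$ on each cycle $Q$ that was set aside. As $|Q|\ge8$, this is at most $\frac43|Q|-\frac23$. Each ear is requested by at most one leader, so these savings cover the extra $\frac23$ of every subsidized leader. Summing gives $\frac43(n-1)+\frac23|W|$. The second inequality follows from $|W|\le2(\lambda(G)-n)$.
\end{proof}

\begin{theorem}\label{thm:tour}
For every connected graph $G$ with at least two vertices, a tour of size at most $\frac43\lambda(G)-\frac23$ can be found in polynomial time. In particular, the graphic TSP has a $\frac43$-approximation algorithm.
\end{theorem}
\begin{proof}
We use induction on $n$. Lemma \ref{lem:cost} covers reduced graphs. For any other graph, we take the first case that applies.

\case{Case 1:} $G$ has a cut vertex. Write $G$ as the union of two smaller connected graphs $G_1,G_2$ that share only this vertex. The restriction of $x^*$ to each $G_i$ is feasible, so $\lambda(G_1)+\lambda(G_2)\le\lambda(G)$. Take the union of the two tours.

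\case{Case 2:} $n\le3$, or a Hamiltonian cycle violates \eqref{eq:red}. Then we have a tour of size $n\le\frac43n-\frac23$.

\case{Case 3:} Another cycle $Q$ violates \eqref{eq:red}. Contract $Q$, deleting loops and merging parallel edges. Then $\lambda(G/Q)\le\lambda(G)-x^*(E[Q])$. Take a tour of $G/Q$ by induction, and view its edges in $G$. Its odd-degree vertices form a set $T\subseteq Q$ of even size. Two complementary sets of edges of the cycle $Q$ have $T$ as their set of odd-degree vertices. Let $J$ be the smaller one. Add the cycle $Q$ and a second copy of $J$. If $J\ne\emptyset$, delete both copies of one edge of $J$. This gives a tour of $G$ with at most $\lfloor\frac32|Q|\rfloor-2\le\frac43x^*(E[Q])$ additional edges.

\smallskip
Condition \eqref{eq:red} can be checked by enumeration, and there are $O(n)$ recursive calls.
\end{proof}

\begin{theorem}\label{thm:path}
For every fixed $\epsilon>0$, the graphic $s$-$t$ path TSP has a polynomial-time $(\frac43+\epsilon)$-approximation algorithm. Moreover, if $d$ is the distance between $s$ and $t$, then we can find in polynomial time an $s$-$t$ tour of size at most
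\[
\min\left\{\tfrac43\lambda_{st}(G)+\tfrac13d,\ \ 2\lambda_{st}(G)-d\right\}.
\]
\end{theorem}
\begin{proof}
The first statement follows from Theorem \ref{thm:tour} and Lemma \ref{lem:TVZ}.

For the second, let $G^+$ be $G$ with a new $s$-$t$ path of length $\ell=d+2$. Giving value $1$ to the new edges shows that $\lambda(G^+)\le\lambda_{st}(G)+\ell$. Take the tour of $G^+$ from Theorem \ref{thm:tour}. All new edges have the same parity in it. If they are odd, delete them. What remains is connected, since every component contains $s$ or $t$, and these are the only vertices of odd degree. If they are even, then at most one of them is unused, so they account for at least $2\ell-2$ copies. Replace these by a shortest $s$-$t$ path of $G$. In both cases we save at least $\ell$ edges. So we get an $s$-$t$ tour of size at most
\[
\tfrac43\big(\lambda_{st}(G)+\ell\big)-\tfrac23-\ell=\tfrac43\lambda_{st}(G)+\tfrac13d .
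\]
The other bound is the standard one. Take a spanning tree and double the edges outside its $s$-$t$ path. This uses at most $2(n-1)-d\le2\lambda_{st}(G)-d$ edges.
\end{proof}

\begin{remark}
Both LP bounds are asymptotically tight. Let $\Theta_k$ be the well-known graph formed by three internally disjoint paths of length $k\ge2$ with common ends. The all-ones vector gives $\lambda(\Theta_k)\le3k$. A tour uses the edges of at least one path an even number of times, so it has size at least $4k-2$. Hence the integrality ratio of (L.P.1) is exactly $\frac43$.

For the path version, take a cycle of length $2j$ with opposite vertices $s$ and $t$, and identify a vertex of $\Theta_k$ with $s$. Then $d=j$, $\lambda_{st}=2j+3k-O(1)$, and every $s$-$t$ tour has size at least $3j+4k-4$. Alternatively, omit $\Theta_k$ and move $t$ to the end of a pendant path of length $k$ attached opposite $s$. Then $d=j+k$, $\lambda_{st}=2j+k-O(1)$, and every $s$-$t$ tour has size at least $3j+k-2$. So, for large graphs with $d/\lambda_{st}\to\rho\in[0,1]$, the worst integrality ratio is exactly $\min\{\frac{4+\rho}3,\,2-\rho\}$. It reaches the value $\frac32$ of \cite{SV14,Gao13} only at $\rho=\frac12$.
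\end{remark}

\end{document}
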